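\documentclass{amsart}
\usepackage{amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\numberwithin{thm}{section}
\newcommand\pp{\mathsf p}
\newcommand\qq{\mathsf q}
\newcommand\R{\mathbb R}

\begin{document}

\title[Barely supercritical blow-up]{Blow-Up For A Scalar Defocusing Barely Energy-Supercritical Wave Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth function $g\geq1$, growing more slowly than every positive power, such that the real-valued $3D$ wave equation $\partial_{tt}u-\triangle u=-u^5g(u)$ has a solution with smooth compactly supported data that blows up in finite time. Hence five is the threshold growth exponent for global regularity in the class of scalar defocusing equations. Blow-up at every supercritical exponent was known for systems with forty components \cite{taosys}.
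\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Cauchy problem
\begin{equation}\label{main}
\left\{\begin{array}{l}
\partial_{tt}u-\triangle u=-u^5g(u),\\
(u,\partial_tu)(0)=(u_0,u_1)\in C_c^\infty(\R^3)\times C_c^\infty(\R^3),
\end{array}\right.
\end{equation}
where $u$ is real-valued and $g\in C^\infty(\R)$ satisfies
\begin{equation}\label{condg}
g\geq1,\qquad |g^{(j)}(y)|\leq C_{j,\epsilon}(1+|y|)^{\epsilon-j}\quad\text{for all }j\geq0,\ \epsilon>0.
\end{equation}
It is a special case of
\begin{equation}\label{nlw}
\partial_{tt}u-\triangle u=-f(u).
\end{equation}
We call (\ref{nlw}) defocusing if $uf(u)\geq0$. The conserved energy is then nonnegative. For $f(u)=|u|^{p-1}u$, the scaling of the equation preserves the energy exactly when $p=5$. Thus (\ref{main}) is defocusing and barely energy-supercritical.

Let us review the regularity theory. J\"orgens \cite{jor} proved that smooth solutions of defocusing equations with growth exponent $p<5$ are global. The equation with $g\equiv1$ was treated by Struwe \cite{str} for radial data and by Grillakis \cite{gri} in general. Tao \cite{taolog} reached $g(u)=\log(2+u^2)$ for radial data (see \cite{bd} for partial symmetry), and Roy \cite{royloglog} reached a small power of $\log\log(10+u^2)$ for all data. Roy \cite{roy} then showed that a good critical theory yields global regularity for some unbounded $g$. Colombo and Haffter \cite{ch} treated $p=5+\delta$, with $\delta$ depending on the size of the data.

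In the other direction, Tao \cite{taosys} constructed, for each $p>5$, a system with a specially designed positive potential of degree $p+1$ that blows up. His proof uses the Nash embedding theorem and needs forty components, and he raised the problem of reducing this number to one. After the work \cite{mrrs} on the Schr\"odinger equation, blow-up for certain pure powers was obtained for complex-valued waves in dimensions at least four \cite{swz,bc}. Real-valued examples were given recently by Cadiot, Ionescu and Palasek \cite{cip} and by Shao, Wei and Zhang \cite{swz2}. In each of these examples the nonlinearity exceeds the critical one by a fixed power. To our knowledge, two questions remained open. Can a scalar defocusing equation in $\R^3$ blow up at every growth exponent $p>5$? Can a barely supercritical defocusing wave equation, or even a system, blow up at all?

Our main result answers both.

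\begin{thm}\label{Thm}
There exist a function $g$ satisfying (\ref{condg}), radial data $u_0,u_1\in C_c^\infty(\R^3)$ and a time $T<\infty$ such that (\ref{main}) has no smooth solution on $[0,T]\times\R^3$.
\end{thm}

\begin{rem}
As in \cite{roy,taosys}, the nonlinearity is part of the construction. Our $g$ is neither even nor monotone, and we make no claim about pure powers with $p$ close to $5$. The theorem shows that a regularity proof for those powers cannot rest only on the equation being scalar and on the sign and size of the nonlinearity.
\end{rem}

We collect some formulas for radial solutions of (\ref{nlw}). Extend $u(t,r)$ evenly in $r$, and define its \emph{profile} at time $t$ by $\gamma_t(x):=[(\partial_t+\partial_r)(ru)](t,x-t)$. Then (\ref{nlw}) is equivalent to
\begin{equation}\label{prof}
\partial_t\gamma_t(x)=-(x-t)f(u(t,x-t)),\qquad u(t,r)=\frac12\int_{-1}^1\gamma_t(t+\tau r)\,d\tau.
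\end{equation}
In a cone $\{t+|r|\leq B\}$, the profile is defined on $[2t-B,B]$. We regard (\ref{prof}) as an ordinary differential equation in $C^k$. A smooth solution continues as long as its profile is bounded, and differences are estimated by Gronwall's inequality. The \emph{line} $x$ is $\{r=x-t\}$. It is incoming for $t<x$ and outgoing for $t>x$. If $f=0$, the profile is constant in time and $u$ is a \emph{free wave}.

Put $a:=t-r$, $b:=t+r$, $P:=\gamma_t(a)$ and $Q:=\gamma_t(b)$. Then
\begin{equation}\label{null}
\partial_bP=\tfrac r2f(u),\quad \partial_aQ=-\tfrac r2f(u),\quad 2r\partial_au=u-P,\quad 2r\partial_bu=Q-u.
\end{equation}
We take $r\geq0$ unless stated otherwise, and we write
\[
\pp:=P-u,\qquad \qq:=u-Q,\qquad \omega:=\frac{r^2f(u)}{\pp\qq}.
\]
A \emph{crossing} from the level $h$ is a compact set $\mathcal T\subset\{r>0\}$ with two properties. First, $\pp,\qq>0$ and $s:=h-u\geq0$ on $\mathcal T$. Second, both null lines through any point of $\mathcal T$, followed backwards, stay in $\mathcal T$ until they reach its \emph{base} $\{s=0\}$. The vector fields $D_-:=2r\pp^{-1}\partial_a$ and $D_+:=2r\qq^{-1}\partial_b$ satisfy $D_\pm s=1$ and
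\begin{equation}\label{hodo}
D_-\qq=\frac{r^2f(u)}{\pp}-1,\qquad D_+\pp=\frac{r^2f(u)}{\qq}+1.
\end{equation}
Along a level curve of $u$ on which $\pp,\qq>0$, we may regard $Q$ as a function of $b$ and $P$ as a function of $a$. Given an order $k$, we call $u$ \emph{$\Lambda$-regular} at a point if these functions satisfy, at that point,
\[
|d^jQ/db^j|\leq\qq(\Lambda\qq)^j,\qquad |d^jP/da^j|\leq\pp(\Lambda\pp)^j,\qquad1\leq j\leq k.
\]

As for notation, $A\lesssim B$ and $A=O(B)$ stand for $|A|\leq CB$, and $A\sim B$ stands for two-sided bounds between positive quantities. For a function on $[-20,12]$ we set
\[
R_k(\gamma):=\max\Big(1,\max_{1\leq j\leq k}\|\gamma^{(j)}\|_{L^\infty}^{1/j}\Big).
\]
We also put $J:=[-6,-4]\cup[\frac52,12]$.

We turn to the ideas of the proof. The scheme comes from \cite{roy}. Once a solution is known to stay below a certain amplitude in some region, $g$ may be changed above that amplitude without affecting the solution there. So $g$ can be built on successive ranges of amplitudes, and a diagonal argument gives a single limiting equation. In \cite{roy} each extension is chosen to preserve regularity. Here it is chosen to concentrate the solution further.

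One extension consists of a thin layer, across which the potential rises by a small amount $\lambda$, and a smooth restoring force above it. The solution climbs the layer, turns around and falls back. During the fall $u_t^2-u_r^2$ increases by about $2\lambda$. This is the hyperbolic form of the free boundary condition in \cite{acf}. If the level curve is almost null, the released energy enters a very thin incoming shell, much as for the bubble walls in \cite{col}. We arrange that the curve almost has a contact of order $m$ with a null line. The shell then has width about $\lambda^{m+1}$ and carries energy about $\lambda^2$. It focuses at the origin with the opposite sign, and the process starts again. For large $m$ the loss of energy is a small power of the gain in amplitude, which gives (\ref{condg}).

We need two estimates that are uniform in the thickness of a layer. The first, proved in Section \ref{S1}, holds up to the axis.

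\begin{prop}{\textbf{``A weak layer''}}\label{P1}
Let $f$ be smooth and supported in $[h-w,h+w]$, with $\|f\|_{L^1}\leq\lambda$ and $\|f\|_{L^\infty}\leq C_0\lambda/w$. Assume that the profile $\gamma$ on the base of a cone satisfies
\[
C_0^{-1}\leq\pm\frac{\gamma(x)-h}{x-x_c}\leq C_0
\]
for some $x_c$ and a fixed sign. If $\lambda$ is small depending on $C_0$, then throughout the cone $|\gamma_t(x)-\gamma(x)|\lesssim_{C_0}\lambda(|x-x_c|+w)$.
\end{prop}

The second, proved in Section \ref{S2}, involves no derivative of $f$ and loses no derivative of the solution.

\begin{prop}{\textbf{``Regularity along level curves''}}\label{P2}
Let $\mathcal T$ be a crossing and $0<\epsilon<1$. Let $\bar\omega\geq0$ and $\eta>0$ be continuous functions of $s$ with $\int\eta\,ds\leq C_0$, and put $\kappa(s):=\exp\int_0^s\bar\omega$. Assume that on $\mathcal T$
\[
|\omega-\bar\omega|+\frac1\pp+\frac1\qq\leq\epsilon\bar\omega+\eta,\qquad \frac1{r\pp}+\frac1{r\qq}\leq\frac\Lambda\kappa.
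\]
If $u$ is $\Lambda$-regular on the base, then it is $C\Lambda\kappa^{-1+4\epsilon}$-regular on $\mathcal T$, where $C=C(k,\epsilon,C_0)$.
\end{prop}

The restoring force is constructed in Section \ref{S3}. We work in the cone $\{t+r\leq12\}$.

\begin{prop}{\textbf{``Model profiles and contact of high order''}}\label{P3}
There is a smooth $\nu\geq0$, supported in $[-5.01,-4.99]$ with $\int\nu\leq10^{-3}$, and for every large even $m$ there is a polynomial $\Pi_m>0$ of degree $m$, with the following properties. Define $\gamma^{[m]}$ on $\R$ by
\begin{equation}\label{model}
\gamma^{[m]}\Big(\int_0^z\Pi_m\Big)=\Pi_m(z)^{-1/2}.
\end{equation}
\begin{enumerate}[(a)]
\item $\|\gamma^{[m]}-(30+x-\nu)\|_{C^1[-20,12]}\leq10^{-3}$, and $\gamma^{[m]}\leq21$ on $(-\infty,-20]$.
\item For large even $m_0,m$ there are $c,\delta_0>0$, a point $a_0$ with $|a_0+5|\leq0.01$, and a set $\mathcal F$ of nonnegative functions supported in $[29,31]$ and bounded in $C^\infty$, such that the following holds. Let $0<\lambda\leq\delta_0$. Let $\gamma^h$, $|h-27|\leq0.01$, be smooth profiles depending continuously on $h$ in $C^{m+1}$, with
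\[
\|\gamma^h-\gamma^{[m_0]}\|_{C^0[-16,12]}+\|\gamma^h-\gamma^{[m_0]}\|_{C^{m+1}(J)}\leq\delta_0.
\]
Then for some $h$ and some $f\in\mathcal F$, the solution with $\gamma_{-2}=\gamma^h$ satisfies $u\geq27.9$ for $|t|\leq2$, $\|\gamma_2\|_{C^{m+1}(J)}\lesssim1$, and
\begin{gather}
|\gamma_2-(30-x-\nu)|\leq2\cdot10^{-3},\qquad \gamma_2'\leq-\tfrac12\ \text{ on }[\tfrac52,12],\label{out1}\\
\gamma_2(a_0+y)=h+c\lambda^m\Pi_m(-y/\lambda)+O(|y|^{m+1}),\label{out2}\\
\gamma_2(x)-h\sim(\lambda+|x-a_0|)^m\ \text{ on }[-8,\tfrac52].\label{out3}
\end{gather}
Moreover, if $R\geq1$ and $|\partial^j\gamma^h|\leq R^j$ on $J$ for $1\leq j\leq k$, then $|\partial^j\gamma_2|\lesssim_kR^j$ on $J$ for these $j$. The constants may depend on $m_0$ and $m$.
\end{enumerate}
\end{prop}

Section \ref{S4} combines these propositions and constructs $g$.

\section{Proof of Proposition \ref{P1}}\label{S1}

After translations and a change of sign, we may take $h=x_c=0$ and the sign $+$. By continuity, it suffices to prove the estimate under the assumption
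\[
|\gamma_t(x)-\gamma(x)|\leq\lambda^{1/2}(|x|+w).
\]
Then $\gamma_t(x)/x\sim1$ for $|x|\geq w$, and $|\gamma_t(x)|\lesssim w$ otherwise.

Consider a point where $|u|\leq w$ and $\max(|a|,|b|)\geq C_1w$, with $C_1$ large. We claim that $a<0<b$ and $|a|\sim b$. By symmetry, suppose that $b$ is the maximum. If $a\geq-c_1b$, with $c_1$ small, then $\gamma_t\gtrsim b$ on the right half of $[a,b]$, while $\gamma_t\geq-C(c_1b+w)$ on the left half. The mean $u$ would exceed $w$. This proves the claim. For $C_1$ large, (\ref{null}) now gives $\partial_au\sim\partial_bu\sim1$ at the point.

Consequently a line $x$ with $|x|\geq C_1w$ meets each level in $[-w,w]$ at most once, with $du/dt\sim1$ and $r\sim|x|$. Along it, $\int r|f(u)|\,dt\lesssim\lambda|x|$. If $|x|<C_1w$, all points of the line with $|u|\leq w$ have $|t|+r\lesssim w$, so the integral is $O(w^2\|f\|_{L^\infty})=O(\lambda w)$. The estimate follows from (\ref{prof}).

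\section{Proof of Proposition \ref{P2}}\label{S2}

The vector field $Z:=\qq^{-1}\partial_b-\pp^{-1}\partial_a$ annihilates $u$, and hence $f(u)$. Put
\[
X_j:=Z^j\log\qq,\quad Y_j:=Z^j\log\pp,\quad E:=(r\pp)^{-1},\quad E':=(r\qq)^{-1}.
\]
We give $X_j,Y_j$ weight $j$ and $E,E'$ weight one. On a level curve, $X_j=(\qq^{-1}d/db)^j\log\qq$. This equals $\qq^{-j-1}d^j\qq/db^j$ plus a polynomial of weight $j$ in the corresponding quantities of lower order. The same holds for $Y_j$, up to sign. So $\Lambda$-regularity is equivalent, up to constants, to $|X_j|+|Y_j|\lesssim\Lambda^j$ for $1\leq j\leq k$.

In the coordinates $(s,b)$ we have $D_-=\partial_s$ and $\qq Z=\partial_b$. In the coordinates $(s,a)$ we have $D_+=\partial_s$ and $\pp Z=-\partial_a$. Therefore, by (\ref{hodo}),
\[
[D_-,Z]=-(\omega-\qq^{-1})Z,\qquad[D_+,Z]=-(\omega+\pp^{-1})Z.
\]
Also $Z\log r=\frac12(E+E')$ and $Z\omega=\omega(E+E'-X_1-Y_1)$. Induction on $j$ gives
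\begin{align*}
D_-X_j&=-(j+1)(\omega-\qq^{-1})X_j-\omega Y_j+\omega\mathcal P+\qq^{-1}\mathcal P,\\
D_+Y_j&=-(j+1)(\omega+\pp^{-1})Y_j-\omega X_j+\omega\mathcal P+\pp^{-1}\mathcal P.
\end{align*}
Each $\mathcal P$ denotes a universal polynomial, homogeneous of weight $j$, in $E,E'$ and the $X_i,Y_i$ with $1\leq i<j$.

Let $\vartheta:=\epsilon\bar\omega+\eta$ and $M(s):=\Lambda\exp\int_0^s(4\vartheta-\bar\omega)$, so that $E+E'\leq M$. We show by induction that $|X_j|,|Y_j|<C_jM^j$. For $C_j$ large this holds on the base. Suppose that it fails, and take a point with least $s$ where equality occurs, say for $X_j$. At this point
\[
D_-|X_j|\geq C_j(M^j)'=j(4\vartheta-\bar\omega)C_jM^j.
\]
On the other hand, the equation gives
\[
D_-|X_j|\leq\big((j+2)\vartheta-j\bar\omega\big)C_jM^j+C\epsilon^{-1}\vartheta M^j,
\]
with $C$ depending only on $j,C_1,\dots,C_{j-1}$. Since $j+2<4j$, this is a contradiction for $C_j$ large. Finally, $M\leq e^{4C_0}\Lambda\kappa^{-1+4\epsilon}$.

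\section{Proof of Proposition \ref{P3}}\label{S3}

In this section $|t|\leq2$, and $f$ always vanishes near the values that $u$ takes at $t=\pm2$.

\medskip
\noindent\textit{Step 1: the differentiated equations.}
By (\ref{null}), for $j\geq1$ the function $\partial_b\partial_a^jP=\frac12\partial_a^j(rf(u))$ is a finite sum of terms
\[
f^{(i)}(u)\,H(r,u,P)\prod_l\partial_a^{j_l}P,\qquad j_l\geq1,\quad i+\sum j_l\leq j,\quad\sum j_l\leq j-1,
\]
with $H$ smooth for $r>0$. There is a similar formula for $\partial_a\partial_b^jQ$. On the lines $x\in J$ we have $r\geq\frac12$. Integration along these lines and induction on $j$ give the following facts for solutions with bounded profile.
\begin{enumerate}[(i)]
\item If $|f^{(j)}|\lesssim R^j$, and $|\gamma_{-2}^{(j)}|\lesssim R^j$ on $J$, for $j\leq k$, then $|\gamma_2^{(j)}|\lesssim R^j$ on $J$. If $f$ is bounded in $C^k$, then also $|\partial^j(\gamma_2-\gamma_{-2})|\lesssim R^{j-1}$ on $J$ for $1\leq j\leq k$.
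\item For $f$ bounded in $C^{k+1}$, the $k$-jet of $\gamma_2$ at $x\in J$ depends in a locally Lipschitz way on the $k$-jet of $\gamma_{-2}$ at $x$ and on the values of $u$ along the line $x$. The same is true at intermediate times, on any part of a line where $r\geq\frac12$.
\end{enumerate}
The last assertion of (b) follows from (i).

\medskip
\noindent\textit{Step 2: a reference solution.}
Choose a smooth even concave function $U$ with $U(t)=30-|t|$ for $|t|\geq1$, such that $U''$ is a negative constant near $0$. Then $U''=-f_0(U)$ for a smooth $f_0\geq0$ that is supported in $[29,31]$ and positive near $U(0)$. The profile of $U$ is $U(t)+(x-t)U'(t)$. It equals $30+x$ at $t=-2$ and $30-x$ at $t=2$.

Let $n\in C_c^\infty(-1,1)$ satisfy $0\leq n\leq1$ and $n''(0)<0$, with $n(z)=1$ exactly at $z=0$. Put $\nu(x):=8n((x+5)/\rho)$, and solve with the force $f_0$ and $\gamma_{-2}=30+x-\nu$. For $t\geq-4$, the mean of $\nu$ over $[t-r,t+r]$ is at most $\int\nu=O(\rho)$. Gronwall's inequality therefore gives
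\[
u=U+O(\rho),\qquad\gamma_t=U+(x-t)U'-\nu+O(\rho).
\]
By (i), $\gamma_2(-5+\rho z)\to35-8n(z)$ in $C^2_{\rm loc}$ as $\rho\to0$. By (ii), $\gamma_2'=-1+O(\rho)$ on $[\frac52,12]$. On the outgoing lines $a\in[-5-\rho,-5+\rho]$, (\ref{null}) and (ii) give
\[
2u_b=U'+O(\rho),\qquad4u_{bb}=U''+O(\rho),\qquad2u_a=U'+\nu(a)/r+O(\rho).
\]
Fix $\rho$ so small that $\nu$ has the stated properties and the following hold.
\begin{itemize}
\item We have $u>27.9$, and (\ref{out1}) holds with strict inequalities.
\item On $[-8,\frac52]$, the function $\gamma_2$ has a unique minimum point $a_0$. It satisfies $\gamma_2''(a_0)>0$, $|a_0+5|<0.01$ and $|\gamma_2(a_0)-27|<0.01$.
\item On the line $a_0$, the function $u$ has a unique maximum point. At that point $u_{bb}<0$, $u_a>0$ and $f_0(u)>0$.
\end{itemize}
By Step 1, these properties persist under $C^2$-small changes of $\gamma_{-2}$.

\medskip
\noindent\textit{Step 3: the polynomials.}
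Extend $30+x-\nu$ from $[-20,12]$ to a smooth positive function $\bar\gamma$ that is constant near $\pm\infty$ and at most $20$ on $(-\infty,-20]$. Solve $B'=\bar\gamma(B)^{-2}$, $B(0)=0$, and take $S$ with $[-20,12]\subset B((-S/2,S/2))$. Choose a polynomial $\Pi$ very close to $B'$ in $C^2[-2S,2S]$, and set
\[
\Pi_m(z):=\Pi(z)+(z/S)^m.
\]
For large even $m$, we have $\Pi_m\geq1$ outside $[-2S,2S]$ and $\Pi_m\geq\Pi>0$ inside. Also $\Pi_m-\Pi$ tends to zero in $C^2[-S/2,S/2]$. Hence (a) holds, and the three properties of Step 2 hold for each $\gamma^{[m]}$.

\medskip
\noindent\textit{Step 4: changing the force at the turning point.}
Let $u^0$ be the solution with force $f_0$ and initial profile $\gamma^{[m_0]}$, and let $\gamma_2^0$ be its final profile. Define $a_0$ by Step 2 for this solution, and let $u_*$ be the maximum of $u^0$ on the line $a_0$. For $\chi\in C_c^\infty$ and small $\sigma$, the force
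\[
f(u):=f_0(u)+\sigma^{3/2}\chi\big((u-u_*)/\sigma\big)
\]
is nonnegative and supported in $[29,31]$. Keeping the initial profile, we change $u$ and $\gamma_t$ by $O(\sigma^{3/2})$. Since $4\partial_b\partial_aP=f'(u)(u-P)-f(u)$,
\begin{equation}\label{born}
(\gamma_2-\gamma_2^0)'(a)=\frac{\sigma^{1/2}}4\int\chi'\Big(\frac{u-u_*}\sigma\Big)(u-P)\,db+O(\sigma^{3/2}).
\end{equation}
Let $|a-a_0|\leq y_0$, with $y_0$ fixed and small. The maximum of $u^0$ on the line $a$ is nondegenerate, so the integrand is supported on a set of length $O(\sigma^{1/2})$. Thus (\ref{born}) is $O(\sigma)$.

Now let $a=a_0+\sigma z$ with $z$ bounded. Write $b=b_*+c'\sigma^{1/2}\tau$, where $b_*$ is the maximum point on the line $a_0$. For a suitable $c'$, Taylor's formula gives $(u-u_*)/\sigma=c_2z-\tau^2+O(\sigma^{1/2})$ for bounded $\tau$, and only bounded $\tau$ contribute. It follows that
\[
\psi(z):=\sigma^{-1}\gamma_2'(a_0+\sigma z)=c_0z+c_1(I\chi')(c_2z)+O(\sigma^{1/2}).
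\]
Here $c_0,c_1,c_2>0$ do not depend on $\chi$, and $I\varphi(z):=\int_\R\varphi(z-\tau^2)\,d\tau$ is the Abel transform. By (i), every derivative of $\psi$ is $O(\sigma^{-2})$. Interpolating with a derivative of very high order, we see that the error tends to zero in $C^m_{\rm loc}$.

Polar coordinates give $I^2\varphi'=\pi\varphi$ for $\varphi\in C_c^\infty$. The function $\pi^{-1}I\varphi$ vanishes near $-\infty$, and its $j$-th derivative is $O(z^{-1/2-j})$ at $+\infty$. Cut it off smoothly on $[N,2N]$ and call the result $\chi$. Then $I\chi'-\varphi$ vanishes on $(-\infty,N]$, and it is $O(1/N)$ on $\R$.

We can therefore choose $\chi=\chi_\theta$, affine in $\theta=(\theta_0,\dots,\theta_{m-1})$, so that the limit $\psi_\theta$ of $\psi$ satisfies, for some $z_0\in(0,1]$,
\[
\psi_\theta(z)=z^{m-1}+\sum_{i=0}^{m-1}\theta_iz^i\quad(|z|\leq z_0),\qquad z\psi_0(z)>0\quad(z\neq0).
\]
Denote the corresponding force by $f^\theta$.

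\medskip
\noindent\textit{Step 5: choice of the parameters.}
By the $O(\sigma)$ bound for (\ref{born}), there is $z_1>z_0$ such that, for $|\theta|_\infty\leq1$ and all small $\sigma$,
\begin{equation}\label{sign}
y\gamma_2'(a_0+y)>0\qquad(z_1\sigma\leq|y|\leq y_0).
\end{equation}
Choose successively $\varrho$, $\sigma$ and $\delta_0$ small, and put $\mathcal F:=\{f^\theta:|\theta|_\infty\leq\varrho\}$. From now on the initial profile is $\gamma^h$. By Step 1, we can arrange the following for all $h$ and all $f^\theta\in\mathcal F$:
\begin{itemize}
\item $u\geq27.9$, $\|\gamma_2\|_{C^{m+1}(J)}\lesssim1$, and (\ref{out1}), (\ref{sign}) hold;
\item $\|\psi-\psi_\theta\|_{C^m[-z_1,z_1]}\leq\varrho/2$, so that (\ref{sign}) extends to $z_0\sigma\leq|y|\leq y_0$;
\item $\gamma_2-\gamma_2(a_0)\gtrsim1$ on the part of $[-8,\frac52]$ where $|x-a_0|\geq y_0$.
\end{itemize}

Let $Y(y):=c\lambda^m\Pi_m(-y/\lambda)$, where $c$ is chosen so that $\sigma^{-1}Y'(\sigma z)$ is monic. Its other coefficients are $O(\lambda)$. Let $\Theta(\theta,h)$ consist of the first $m$ Taylor coefficients at $0$ of $\psi(z)-\sigma^{-1}Y'(\sigma z)$. For $\delta_0$ small, the continuous map
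\[
(\theta,h)\mapsto\big(\theta-\Theta(\theta,h),\ \gamma_2(a_0)-Y(0)\big)
\]
sends $[-\varrho,\varrho]^m\times[26.99,27.01]$ into itself. By Brouwer's theorem it has a fixed point. There, for $|y|\leq z_0\sigma$,
\[
|\gamma_2(a_0+y)-h-Y(y)|\leq\varrho\,\sigma^2|y/\sigma|^{m+1}\leq\tfrac12Y(y).
\]
The last inequality holds when $\varrho$ is small in terms of $\Pi_m$. Since $Y(y)\sim(\lambda+|y|)^m$, this and the three properties above give (\ref{out2}) and (\ref{out3}).

\section{Construction of the function $g$}\label{S4}

The next lemma describes one extension of the nonlinearity, in normalized variables. The function $f_o$ represents all the previous extensions.

\begin{lem}\label{L}
For large even $m_0,m$ there is $\delta\in(0,10^{-3})$ with the following property. Let $K\geq m+3$, let $\lambda$ be small depending on $m_0,m,K$, and let $\mu\geq0$ be small depending on $m_0,m,K,\lambda$. Suppose that $\gamma$ and $f_o$ are smooth, and
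\[
\|\gamma-\gamma^{[m_0]}\|_{C^{m+2}[-20,12]}\leq\delta,\qquad\operatorname{supp}f_o\subset[-\delta,\delta],\qquad|f_o|\leq1.
\]
Then there are a smooth $\phi\geq0$ supported in $[26.9,31]$, a number $b_0\in[10.9,11.1]$, and $d,G>0$, such that:
\begin{enumerate}[(a)]
\item $\phi\leq\lambda^{-m-3}$, $\|\phi\|_{C^j}\leq C(j,m_0,m,\lambda)$ for all $j$, and
\[
d\sim\lambda^{m+1},\qquad G\sim\lambda^{(1-m)/2},\qquad\lambda^2\leq G^2d\leq200\lambda^2,
\]
with implicit constants depending only on $m_0,m$.
\item The solution $u$ of (\ref{nlw}) with $f=\mu u^5+f_o+\phi$ and profile $\gamma$ at $t=-4$ exists on $\{-4\leq t\leq b_0-4d,\ t+r\leq b_0+12d\}$. It satisfies $|u|\leq26.5\,G$ there.
\item The profile $\tilde\gamma$ at time $-4$ of $-G^{-1}u(b_0+dt,dr)$ satisfies
\[
\|\tilde\gamma-\gamma^{[m]}\|_{C^0[-20,12]}\leq\lambda^{1/2},\qquad R_k(\tilde\gamma)\leq\max\big(\lambda^{-1/(4K^2)},\tfrac12R_k(\gamma)\big)
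\]
for $1\leq k\leq K$.
\end{enumerate}
\end{lem}

We first deduce Theorem \ref{Thm} from it.

\medskip
\noindent\textit{The iteration.}
Fix large even integers $m_0<m_1<\cdots$ and put $K_i:=m_i+3$. We apply Lemma \ref{L} repeatedly, in finite blocks indexed by $i\geq1$. The first application in block $i$ uses the pair $(m_{i-1},m_i)$, and the others use $(m_i,m_i)$. All of them use $K=K_{i+1}$ and $\lambda=\lambda_i$. Let $\delta_i$ be the smaller of the two values of $\delta$ occurring in block $i$. The decreasing sequence $(\lambda_i)$ is fixed first, as small as required below. The lengths of the blocks are chosen afterwards.

Start with $\gamma=\gamma^{[m_0]}$, $f_o=0$ and a small $\mu_0>0$. After an application, the rescaled function in (c) solves (\ref{nlw}) with nonlinearity $\tilde\mu u^5+\tilde f_o$, where
\[
\tilde\mu=(G^2d)^2\mu\leq\tfrac12\mu,\qquad\tilde f_o(u)=-d^2G^{-1}(f_o+\phi)(-Gu).
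\]
By (a), for $\lambda_i$ small we have $|\tilde f_o|\leq1$, and $\tilde f_o$ is supported where $|u|\leq\min(\delta_i,\delta_{i+1})$. By (c) and interpolation,
\begin{equation}\label{interp}
R_k(\tilde\gamma)\leq\lambda_i^{-1/(4k^2)}\quad\Longrightarrow\quad\|\tilde\gamma-\gamma^{[m_i]}\|_{C^{k-1}}\lesssim_{k,m_i}\lambda_i^{1/(4k)}.
\end{equation}
The bound $R_{K_i}\leq\lambda_i^{-1/(4K_i^2)}$ holds at the start of the first block if $\lambda_1$ is small, and (c) preserves it within block $i$. So (\ref{interp}) with $k=K_i$ allows the block to continue for as long as we wish. By (c), after finitely many applications we also have $R_{K_{i+1}}\leq\lambda_i^{-1/(4K_{i+1}^2)}$, and $\mu$ is as small as block $i+1$ requires. Then (\ref{interp}) with $k=K_{i+1}$ allows that block to begin, with its bound on $R_{K_{i+1}}$ satisfied.

\medskip
\noindent\textit{The limiting equation.}
Number all the applications by $n\geq0$. Put $A_0=1$, $L_0=\mu_0^{1/2}$, $T_0=4L_0$, and
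\[
A_{n+1}=G_nA_n,\qquad L_{n+1}=d_nL_n,\qquad T_{n+1}=T_n+b_{0,n}L_n.
\]
Then $\mu_n=A_n^4L_n^2$. We may assume $d_n\leq\frac12$ and $G_n\geq2$, so $A_n\to\infty$ and $(T_n)$ is bounded. Define
\[
g(y):=1+\sum_{n\geq0}\mu_n^{-1}z_n^{-5}\phi_n(z_n),\qquad z_n:=(-1)^ny/A_n.
\]
The summands are nonnegative and have disjoint, locally finite supports. Hence $g$ is smooth and $g\geq1$.

For $n$ in block $i$ we have $G_n\geq\lambda_i^{-m_i/4}$, and so
\[
\mu_n/\mu_{n+1}\leq\lambda_i^{-4}\leq G_n^{16/m_i}.
\]
As $m_i\to\infty$, this implies $\mu_n^{-1}\lesssim_\epsilon A_n^\epsilon$ for every $\epsilon>0$. The bounds in (a) for block $i$ are known before block $i-1$ ends. By lengthening that block, we ensure that $\|\phi_n\|_{C^i}\leq A_n^{1/i}$ throughout block $i\geq2$. This proves (\ref{condg}).

\medskip
\noindent\textit{The singularity.}
Extend $\gamma^{[m_0]}$ from $[-20,12]$ to a function in $C_c^\infty(\R)$ with integral zero. By (\ref{prof}), it is the profile at time $-4$ of smooth compactly supported radial data. Rescaling by $L_0$ gives $(u_0,u_1)$.

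We identify the solution in the $n$-th application with $(-1)^nA_n^{-1}u(T_n+L_nt,L_nr)$. Let
\[
D_n:=\{0\leq t\leq T_n-4L_n,\ t+r\leq T_n+12L_n\}.
\]
We claim that $u$ solves (\ref{main}) on $D_n$, with $|u|\leq26.5A_n$. On $D_0$ the bound follows from Proposition \ref{P3}(a). The summands of $g$ with index at least $n$ vanish for $|y|\leq26.5A_n$, so they do not affect the equation on $D_n$. The claim follows by induction from (b).

A smooth solution on $[0,\sup_nT_n]\times\R^3$ would agree with $u$ on each $D_n$, by uniqueness in cones. But (c) gives $|u(T_n-4L_n,0)|\geq25A_n\to\infty$. This proves Theorem \ref{Thm}.

\subsection{Proof of Lemma \ref{L}}

Implicit constants may depend on $m_0,m$, and also on $K$ in estimates of order up to $K$. Constants denoted $C_\lambda$ may depend on $\lambda$ as well. The symbol $o(1)$ refers to $\lambda\to0$, uniformly in $\gamma$ and $f_o$. Fix $k\leq K$ and put $R:=R_k(\gamma)$. The objects we construct do not depend on $k$.

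In Steps 1--4 we construct $\phi$ and study the solution $v$ with nonlinearity $\phi$ alone, in the cone $\{t+r\leq12\}$. Its profile is denoted by $\gamma_t$, with $\gamma_{-4}=\gamma$.

\medskip
\noindent\textit{Step 1: the ascent and the turn.}
Fix $\zeta\in C_c^\infty(0,1)$ with $\zeta\geq0$ and $\int\zeta=1$. For $|h-27|\leq0.01$, set
\[
w:=\lambda^{m+3},\qquad\phi^h(v):=\lambda w^{-1}\zeta\big((h-v)/w\big).
\]
We refer to $\{h-w\leq v\leq h\}$ as the layer. Solve with the force $\phi^h$ for $-4\leq t\leq-2$. Propositions \ref{P3}(a) and \ref{P1} give $\gamma_t=\gamma+O(\lambda)$. Hence $|v-30-t|\leq0.01$, and the layer lies in $|t+3|\leq0.03$.

On and near the lines $x\in J$ we therefore have $r\sim v-P\sim Q-v\sim1$ in the layer. Each of these lines passes through it once, and its exit point belongs to a crossing for $-v$ of diameter $O(w)$. The transverse lines also pass through it only once, as in Section \ref{S1}. So the profile on the base is still $\gamma$. Proposition \ref{P2}, with $\bar\omega=0$, $\eta=C(1+\phi^h)$ and $\Lambda=CR$, gives $|\gamma_{-2}^{(j)}|\lesssim R^j$ on $J$ for $j\leq k$.

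The same argument at order $m+2$ bounds $\gamma_{-2}$ in $C^{m+2}(J)$. By interpolation, $\gamma_{-2}-\gamma=o(1)$ in $C^{m+1}(J)$. Also $\gamma_{-2}$ depends smoothly on $h$. For $\delta$ small, Proposition \ref{P3}(b) provides $h$ and a force $f_1\in\mathcal F$ to be used for $|t|\leq2$. We define
\[
\phi:=\phi^h+f_1.
\]
Since $v<29$ for $t\leq-2$ and $v>h$ for $|t|\leq2$, the function $v$ solves the equation with force $\phi$ up to time $2$. It satisfies (\ref{out1})--(\ref{out3}), and
\begin{equation}\label{reg2}
\|\gamma_2\|_{C^{m+1}(J)}\lesssim1,\qquad|\gamma_2^{(j)}|\lesssim R^j\ \text{ on }J\quad(j\leq k).
\end{equation}

\medskip
\noindent\textit{Step 2: geometry of the descent.}
For $t\geq2$, solve with the force $\phi^h$, and let $\bar v$ be the free wave with profile $\gamma_2$. Positivity of the fundamental solution and (\ref{out1}) give
\[
v\leq\bar v,\qquad|\bar v-30+t|\leq0.005.
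\]
Thus $f_1(v)=0$ for $t\geq2$, the layer lies in $t\leq3.02$, and $\gamma_t=\gamma_4$ for $t\geq4$.

We have $2r(\bar v-h)=\int_a^b(\gamma_2-h)$, and $\gamma_2-h$ changes sign just once, from positive to negative. So $\{\bar v\geq h\}$ contains the past (in $t\geq2$) of each of its points, and $v=\bar v$ on this set. A line $b\geq7$ enters the layer at $a=\alpha(b)$, where $\alpha$ is decreasing and $|\alpha(b)+b-6|\leq0.04$. Define $b_0$ by $\alpha(b_0)=a_0$. Then $|b_0-11|\leq0.05$ and
\begin{equation}\label{curve}
\int_{b_0}^b(h-\gamma_2)=\int_{\alpha(b)}^{a_0}(\gamma_2-h).
\end{equation}

Since $\phi^h\geq0$, the profile increases on outgoing lines and decreases on incoming lines. In the part of the layer where $b\geq7$ we have $a<0$, and hence
\[
r\sim1,\qquad\pp\geq\gamma_2(a)-h\gtrsim\lambda^m,\qquad\qq\geq3.
\]
Lines therefore pass through this part only once. During the passage, $a$ increases by $O(\lambda^3)$ on an incoming line, and $b$ increases by $O(w)$ on an outgoing line.

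If $b\geq8$ and $|b-b_0|\geq\frac12$, then $\pp\gtrsim1$ during the passage, so $Q$ changes by $O(\lambda)$. In the cone $\{t+r\leq8\}$, Proposition \ref{P1} applies. A line $x\leq8$ is outgoing once it has left that cone. Altogether,
\begin{equation}\label{far}
\gamma_4(x)\geq\gamma_2(x)-C\lambda\geq17\qquad(|x-b_0|\geq\tfrac12).
\end{equation}

\medskip
\noindent\textit{Step 3: the descent near $b_0$.}
Let $|b-b_0|\leq\frac12$, so that $\alpha(b)$ lies well inside $[-6,-4]$. Take the segment of the line $b$ in the layer, and follow the outgoing lines backwards from it to the level $h$. This produces a crossing $\mathcal T$. Denote by $r_0,\pp_0,\qq_0$ the values at $(\alpha(b),b)$. By (\ref{out2}), (\ref{out3}) and (\ref{reg2}),
\begin{equation}\label{low}
|\gamma_2^{(j)}|\lesssim\lambda^{-j}(\gamma_2-h)\quad\text{on }[-6,-4],\qquad1\leq j\leq m.
\end{equation}
It follows that $\pp/\pp_0$ and $\qq/\qq_0$ are $1+O(\lambda^2)$ on the base. Also $r/r_0=1+O(\lambda^3)$ on $\mathcal T$. Define
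\[
\kappa(s)^2:=1+\frac{2r_0^2}{\pp_0\qq_0}\int_0^s\phi^h(h-s')\,ds'.
\]
Let $e(s)$ be the maximum of $|\pp/\pp_0-\kappa|$ and $|\qq/\qq_0-\kappa|$ on $\mathcal T$ at the level $s$. As long as $e\leq\lambda\kappa$, integration of (\ref{hodo}) gives
\[
e(s)\leq C\lambda^2\kappa(s)+\int_0^s\frac{\kappa'}{\kappa}\,e.
\]
Thus $e\lesssim\lambda^2\kappa(1+\log\kappa)$. Since $\kappa\lesssim\lambda^{-m/2}$, the bound $e\leq\lambda\kappa$ holds on all of $\mathcal T$. At the exit it gives
\begin{equation}\label{jump}
h-\gamma_4(b)=(1+O(\lambda))\Big(\qq_0^2+\frac{2r_0^2\lambda\qq_0}{\pp_0}\Big)^{1/2}.
\end{equation}

Put $R_*:=\max(1,\lambda^{1/(m+1)}R)$. For $j\geq m+1$ we have $R^j\leq\lambda^m(R_*/\lambda)^j$. Together with (\ref{reg2}) and (\ref{low}), this shows that $v$ is $CR_*/(\lambda\pp_0)$-regular on the base. Moreover $\omega=(1+O(\lambda))\kappa'/\kappa$. Apply Proposition \ref{P2} with
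\[
\bar\omega=\kappa'/\kappa,\qquad\eta=C\lambda^{-m},\qquad\epsilon=(16mK^2)^{-1}.
\]
At the exit $\pp_0\kappa\gtrsim(\lambda\pp_0)^{1/2}\gtrsim\lambda^{(m+1)/2}$. We conclude that, on $|b-b_0|\leq\frac12$ and for $1\leq j\leq k$,
\begin{equation}\label{reg4}
|\gamma_4^{(j)}|\lesssim\Lambda^j(h-\gamma_4)^{j+1},\qquad\Lambda:=\lambda^{-1/(8K^2)}\lambda^{-(m+3)/2}R_*.
\end{equation}
Notice that $R\leq\Lambda\leq C_\lambda R$.

\medskip
\noindent\textit{Step 4: the shell and its tail.}
Let $q_*:=h-\gamma_2(b_0)$ and $r_*:=(b_0-a_0)/2$. Both lie in $[7.9,8.1]$. Set
\[
d:=\frac{c\lambda^{m+1}}{q_*},\qquad G^2:=\frac{2r_*^2q_*}{c\lambda^{m-1}},\qquad\beta:=\frac m{2m+2},\qquad\ell:=\lambda^{(m+1)/m}.
\]
Then $G^2d=2r_*^2\lambda^2$, and (a) holds.

If $\alpha(b)=a_0-\lambda z$ with $z$ bounded, then (\ref{out2}) and (\ref{curve}) give $(b-b_0)/d=\int_0^z\Pi_m+O(\lambda)$. By (\ref{model}) and (\ref{jump}),
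\begin{equation}\label{shell}
-G^{-1}\gamma_4(b_0+dx)=\gamma^{[m]}(x)+O(\lambda)
\end{equation}
on every bounded set of $x$.

For all $|b-b_0|\leq\frac12$, (\ref{out3}) and (\ref{curve}) give $d+|b-b_0|\sim(\lambda+|\alpha(b)-a_0|)^{m+1}$. Hence
\begin{equation}\label{two}
h-\gamma_4(b)\sim1+\Big(\frac\ell{d+|b-b_0|}\Big)^\beta.
\end{equation}
The same computation and (\ref{far}) give, for all $x$,
\begin{equation}\label{tail}
\gamma_4(x)\geq17-C(\ell/|x-b_0|)^\beta.
\end{equation}
If $b=b_0+\ell\xi$ with $\xi<0$ fixed, then $|\alpha(b)-a_0|\sim\lambda^{1/m}$. Only the leading term of $\Pi_m$ then matters in (\ref{out2}), and we obtain
\begin{equation}\label{Gam}
\gamma_4(b_0+\ell\xi)=\Gamma(\xi)+o(1),\qquad\Gamma(\xi):=h-\big(q_*^2+c_*|\xi|^{-2\beta}\big)^{1/2},
\end{equation}
locally uniformly on $\xi<0$, with $c_*\sim1$. The function $\Gamma$ decreases strictly from $h-q_*>17$ to $-\infty$, and it is integrable at $0$. Its parameters lie in a fixed compact set.

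\medskip
\noindent\textit{Step 5: the full nonlinearity.}
Let $v^\mu$ solve the equation with force $\phi+\mu u^5$ and the same data. Give $C^k$ the norm $\max_{j\leq k}R^{-j}\|\partial^j\cdot\|_\infty$. Products, compositions and the average in (\ref{prof}) obey bounds in this norm that do not depend on $R$. Each differentiated form of (\ref{prof}) is linear in the highest derivative. So Gronwall's inequality bounds $\gamma_t$ by $C_\lambda$ in this norm. It then shows that $v^\mu$ exists for small $\mu$, with a profile within $C_\lambda\mu$ of $\gamma_t$. Recovering time derivatives from (\ref{prof}), we find that
\begin{equation}\label{mu}
|\partial^j_{a,b}\big((v^\mu,P^\mu,Q^\mu)-(v,P,Q)\big)|\leq C_\lambda\mu R^j,\qquad j\leq k.
\end{equation}

From now on we work in the cone $\{t+|r|\leq b_0+12d\}$. Averaging (\ref{tail}) shows that $v\geq16$ when $t\geq4$ and $a\leq b_0-C\ell$. The lower bound (\ref{tail}) also holds for $\gamma_t$ with $2\leq t\leq4$, by Step 2 and monotonicity on incoming lines. Thus $v\geq16$ for $t\leq4$ too. It follows that $u=v^\mu$ for $t\leq b_0-C\ell$.

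The remaining cone has size $O(\ell)$, and $v\leq20$ in it. Since $|f_o|\leq1$, a continuity argument in (\ref{prof}) shows that $u$ exists there and that $\phi(u)=0$ there. It also shows that the profile $\gamma^u_t$ of $u$ satisfies
\begin{equation}\label{c0}
|\gamma^u_t-\gamma_4|\leq C\ell^2+C_\lambda\mu\leq\lambda\qquad(t\geq4).
\end{equation}
With (\ref{shell}), this proves the first estimate in (c).

Since $(\ell/d)^\beta\sim G$, the estimates (\ref{shell}), (\ref{tail}) and (\ref{c0}) give
\[
-G^{-1}\gamma^u_t(b_0+dx)\leq\gamma^{[m]}(x)+o(1),
\]
uniformly for $t\geq4$ and $x\leq12$. By Proposition \ref{P3}(a), the mean of $\gamma^{[m]}$ over an interval in $(-\infty,12]$ with midpoint at most $-4$ does not exceed $26.01$. (If the interval contains $-20$, split it there.) Hence $u\geq-26.5\,G$ in the region of (b). Also $u\leq C$ there, so (b) holds.

\medskip
\noindent\textit{Step 6: the shell passes the earlier layers.}
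We have no bounds for the derivatives of $f_o$, so we use Proposition \ref{P2} once more. From now on $P,Q,\pp,\qq$ refer to $u$. Put $W_j:=b_0+d[-20-K+j,12]$, and write $a=b_0+\ell\xi$, $b=b_0+\ell\xi'$.

Let $V(\xi,\xi')$ be the mean of $\Gamma$ over $[\xi,\min(\xi',0)]$. It is strictly decreasing in both variables for $\xi\leq\xi'\leq0$. By (\ref{two}), (\ref{Gam}) and (\ref{c0}), $u=V+o(1)$ uniformly for $\xi$ in a compact subset of $(-\infty,0)$. Moreover $u\geq15$ for $\xi\leq-C$, and $u\leq-10$ for $\xi\geq-1/C$.

There is a unique $\xi_*<0$ with $V(\xi_*,0)=0$, and $\Gamma(\xi_*)>0$. Choose a small box
\[
\mathcal B:=\{|\xi-\xi_*|\leq\eta_0,\ \xi'\geq-\eta_0\},
\]
with $\eta_0$ independent of $\lambda$ and $\delta$, on which
\[
|u|\leq1,\qquad Q\leq-10,\qquad\pp\sim h-P\sim1,\qquad\qq\sim h-Q,\qquad r\sim\ell.
\]
In $\mathcal B$ we have $-\partial_\xi u\sim1$ and $-\partial_{\xi'}u\gtrsim1$. We now fix $\delta$ small in terms of $\eta_0$.

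By the strict monotonicity of $V$, a line $b\in W_0$ meets $\{|u|\leq\delta\}$ only inside $\mathcal B$, and so only once. Its exit point belongs to a crossing from the level $\delta$, which lies within $O(\delta)$ of $(\xi_*,0)$. In the past of the base of this crossing we have $u\geq\delta$. This follows from the monotonicity of $u$ inside $\mathcal B$, and from that of $V$ outside it. Hence $u=v^\mu$ in that past.

By (\ref{reg4}), $v$ is $C\Lambda$-regular in $\mathcal B$. A $j$-th derivative along a level curve is a polynomial in $1/\pp$, $1/\qq$, $\pp$, $\qq$ and their partial derivatives, with total order $j$. Thus (\ref{mu}) shows that $u$ is $C\Lambda$-regular on the base when $\mu$ is small. On the crossing,
\[
|\omega|+\pp^{-1}+\qq^{-1}\lesssim1,\qquad(r\pp)^{-1}+(r\qq)^{-1}\lesssim\ell^{-1}\leq\Lambda.
\]
Proposition \ref{P2}, with $\bar\omega=0$, shows that $u$ is $C\Lambda$-regular at the exit points of the lines $b\in W_0$. At these points $\qq\sim G$.

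\medskip
\noindent\textit{Step 7: the shell focuses.}
After its exit, a line $b\in W_0$ sees only the force $\mu u^5$. We follow it through the axis by allowing $r<0$, and set $Q_j:=\partial_b^jQ$. Since $Q=\partial_b(2ru)$,
\begin{equation}\label{last}
\partial_aQ_j=-\tfrac\mu2\partial_b^j(ru^5),\qquad2r\partial_b^ju=Q_{j-1}-j\partial_b^{j-1}u\quad(j\geq1).
\end{equation}
On the exit curve, $r\sim\ell$ and $d/db=\partial_b-(\qq/\pp)\partial_a$. Using (\ref{last}) repeatedly, we write $Q_j-d^jQ/db^j$ as $\mu$ times a polynomial in derivatives of $\pp,\qq$ along the curve. This polynomial has total order at most $j$, and its coefficients are bounded by $C_\lambda$. Step 6 therefore gives, on the exit curve,
\begin{equation}\label{final}
|Q_j|\leq CG(\Lambda G)^j+C_\lambda\mu R^j.
\end{equation}

We claim that, after the exit, (\ref{final}) holds for $b\in W_{j-1}$ and $|\partial_b^ju|\leq C_\lambda R^j$ holds for $b\in W_j$. We use induction on $j$, starting from $|u|+|Q|\leq C_\lambda$. By the second identity in (\ref{last}), $\partial_b^j(ru^5)$ is expressed through $Q_{j-1}$ and derivatives of $u$ of order less than $j$, with no division by $r$. Integrating the first identity then gives (\ref{final}). The bound for $\partial_b^ju$ follows from (\ref{last}) when $|r|\geq d/2$. When $|r|\leq d/2$, it follows from
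\[
\partial_b^ju(a,b)=\int_0^1\tau^jQ_j\big(a,a+\tau(b-a)\big)\,d\tau.
\]
This proves the claim.

Finally, take $\mu$ small in (\ref{final}), and recall that $R\leq\Lambda$ and $dG\sim\lambda^{(m+3)/2}$. We obtain
\[
R_k(\tilde\gamma)\lesssim\Lambda Gd\lesssim\lambda^{-1/(8K^2)}\max\big(1,\lambda^{1/(m+1)}R\big).
\]
For small $\lambda$, this implies the second estimate in (c). The proof of Lemma \ref{L} is complete.

\end{document}
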